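\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\tc}{tc}
\DeclareMathOperator{\wgt}{wgt}
\DeclareMathOperator{\cupl}{cup}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\stsys}{stsys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Img}{Im}
\newcommand{\catsys}{\cat_{\mathrm{sys}}}
\newcommand{\catst}{\cat_{\mathrm{stsys}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
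\newcommand{\cN}{\mathcal{N}}
\newcommand{\MU}{\underline{MU}}

\title{Systolic category as a lower bound for L-S category}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{systolic category, L-S category, category weight, projective space, stable systole}
\subjclass[2020]{Primary: 53C23, 55M30; Secondary: 55R70, 55P35}

\begin{document}
\begin{abstract}
In 2006, M.~Katz and Y.~Rudyak defined the systolic category of a closed manifold, and found it to be at most the L-S category in all their examples. This inequality was later established up to dimension $4$. We prove it for every closed manifold. In the orientable case we improve the bound to the weight of the top class, by stretching the simplex coordinates of the projective spaces of the loop space. We also show that the stable systolic category of every closed orientable manifold is its rational cup-length, and that so is the systolic category when the manifold is simply connected with torsion-free homology.
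\end{abstract}
\maketitle

\section{Introduction}

Systolic category was defined by Katz and Rudyak \cite{KR1} to organise the curvature-free volume estimates of Loewner, Pu and Gromov \cite{Gr}. Roughly, the $k$-systole $\sys_k(g)$ of a Riemannian metric $g$ on a closed $n$-manifold $M$ is the least volume of a $k$-cycle which does not bound. The systolic category $\catsys(M)$ is the greatest $d$ for which there are a partition $n=k_1+\cdots+k_d$ into positive integers and a constant $C$ such that
\begin{equation}\label{eq:sys}
\sys_{k_1}(g)\cdots\sys_{k_d}(g)\le C\vol(g)\qquad\text{for every metric $g$ on $M$.}
\end{equation}
Using stable systoles instead, one obtains the stable systolic category $\catst(M)$. The name refers to the Lusternik-Schnirelmann (L-S) category $\cat(M)$, normalised so that $\cat(M)\le t$ when $t{+}1$ open sets contractible in $M$ suffice to cover $M$.

For orientable $M$, the rational cup-length $\cupl(M;\Q)$ bounds all three invariants from below:
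\[
\cupl(M;\Q)\le\catst(M)\le\catsys(M),\qquad \cupl(M;\Q)\le\cat(M).
\]
The first inequality is a theorem of Gromov. Upper bounds have been harder to find, since they require metrics violating \eqref{eq:sys}. We consider two questions which, to our knowledge, have remained open.

The first comes from \cite{KR1} (see also \cite{Ka}): is $\catsys(M)\le\cat(M)$ for every $M$? The two numbers agree in dimensions at most $3$ by \cite{KR1,KR2}, though not in general. Dranishnikov, Katz and Rudyak \cite{DKR} obtained the inequality for $4$-manifolds. They also proved $\catsys(M)\le(n+\operatorname{cd}\pi_1(M))/2$, a bound which $\cat(M)$ satisfies as well \cite{Dr}.

The second is the problem of Dranishnikov and Rudyak \cite{DR}: is $\catst(M)=\cupl(M;\Q)$ for orientable $M$? They proved this for simply connected manifolds of dimension at most $7$, and Ryu \cite{Ry} proved it for products of real homology spheres. Brunnbauer \cite{Br} decided when the stable form of \eqref{eq:sys} holds with all $k_i$ equal.

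We answer both questions affirmatively in all dimensions. Our starting point is the method of Iwase and Miyata \cite{IM}, based on \cite{IS}. They determine the topological complexity of $S^3/Q_8$ by testing a single class, the top class, on the fibrewise projective spaces of a fibrewise loop space. We give this test a metric meaning. The $t$-th projective space maps to the simplex $\Delta^t$, and we stretch this simplex by a factor $L$. If the top class comes from the $t$-th projective space, the volume grows at most like $L^t$. On the other hand, a cycle of volume much less than $L$ can be pushed into the fibres over the simplex, and so it bounds. Thus every systole grows at least like $L$, and \eqref{eq:sys} forces $d\le t$.

The geometric tools have their own history. Rescaling a metric along a map to a polyhedron is familiar from collapsing arguments (see Babenko-Sabourau \cite{BS}). Averaging over translates of a cubical grid comes from the deformation theorems of Federer-Fleming \cite{FF} and White \cite{Wh2}. The use of Hopf's cancellation argument to control volumes is due to White \cite{Wh1} and Babenko \cite{Ba}, and it is also the basis of \cite{Br}. We prove the versions that we need.

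In \S\ref{sect:results} we formulate three theorems and reduce the main one to a lemma, which is proved in \S\ref{sect:lemma}. The other two are proved in \S\ref{sect:stable} and \S\ref{sect:free}. Throughout, $M$ is a closed connected smooth manifold of dimension $n\ge1$, metrics are smooth, and homology is singular, with integer coefficients if none are shown. We write $\cH^k$ for the $k$-dimensional Hausdorff measure, normalised to be the Lebesgue measure on $\R^k$.

\section{Results}\label{sect:results}

We begin with the systoles. The volume of a Lipschitz singular chain $\sum a_i\sigma_i$ with coefficients in $\Z$, $\R$ or $\F_2$ is $\sum|a_i|\vol(\sigma_i)$, where $|1|=1$ in $\F_2$. The infimum of the empty set is $\infty$.

\begin{definition}[cf.\ \cite{KR1,DKR}]\label{def:sys}
Let $g$ be a metric on $M$ and $1\le k\le n$.
\begin{enumerate}
\item The stable norm $\|x\|$ of $x\in H_k(M;\R)$ is the infimum of the volumes of real cycles representing $x$. The stable systole $\stsys_k(g)$ is the infimum of $\|x\|$ over the non-zero $x$ in the image of $H_k(M)$.
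\item The systole $\sys_k(g)$ is the infimum of $\stsys_k(g)$ and the volumes of all non-bounding $k$-cycles, with coefficients in $\Z$ or $\F_2$, in all covering spaces of $M$.
\end{enumerate}
\end{definition}

\begin{remark}
The choice of cycles in (2) does not affect our results. The lower bounds for $\catsys$ use only $\sys_k\le\stsys_k$. The upper bounds allow cycles with arbitrary local coefficients, measured by their supports. In particular, one may restrict (2) to regular coverings. Non-contractible loops are included in (2), since such a loop does not bound in the covering given by the subgroup it generates.
\end{remark}

The comass of a $k$-form is the supremum of its values on orthonormal $k$-frames. Suppose that $H^k(M;\R)$ has a basis of integral classes represented by closed forms of comass at most $\mu$. Every non-zero $x$ in the image of $H_k(M)$ pairs to a non-zero integer with one of them, and hence
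\begin{equation}\label{eq:comass}
\stsys_k(g)\ge1/\mu.
\end{equation}

For orientable $M$, let $\cN(M)$ be the set of $m=(m_1,\dots,m_n)\in\Z_{\ge0}^n$ such that $\sum_k km_k=n$ and some product of real cohomology classes, with $m_k$ factors of degree $k$ for each $k$, is non-zero. By Poincar\'e duality, $\cupl(M;\Q)$ is the maximum of $\sum_km_k$ on $\cN(M)$.

\begin{fact}[Gromov {\cite[\S7.4]{Gr}}; see also \cite{BK}]\label{fact:gromov}
Let $M$ be orientable and $m\in\cN(M)$. There is a constant $C$ such that $\prod_{m_k>0}\stsys_k(g)^{m_k}\le C\vol(g)$ for every $g$.
\end{fact}

Next we recall projective spaces, in the form of fibrewise joins. Let $(K,A)$ be a CW pair with $K$ connected and $A\ne\emptyset$. A map $f:X\to K$ is \emph{compressible} on $U\subset X$ if $f|_U$ is homotopic to a map into $A$.

\begin{definition}[\cite{Sc}]
Let $P^t(K,A)$ be the space of formal convex combinations $s_0\ell_0+\cdots+s_t\ell_t$ of paths $\ell_i$ in $K$ which start in $A$ and have a common end point, with the join topology. The end point and the coefficients define maps
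\[
e_t:P^t(K,A)\to K,\qquad s=(s_0,\dots,s_t):P^t(K,A)\to\Delta^t.
\]
When $A$ is a point, we write $P^t\Omega K$ for $P^t(K,A)$.
\end{definition}

The path $\ell_i$ shows that $e_t$ is compressible on the open set $\{s_i>0\}$. In particular, when $A$ is a point, $e_t^*$ kills all products of $t{+}1$ classes of positive degree.

\begin{fact}[\cite{Sc}, \cite{CLOT}]\label{fact:ganea}
The map $e_t$ is a fibration with $(t{-}1)$-connected fibre. When $A$ is a point, it is equivalent to the inclusion of the $t$-th projective space of $\Omega K$ in $B\Omega K\simeq K$, and it has a section if and only if $\cat(K)\le t$.
\end{fact}

\begin{definition}
For oriented $M$, the \emph{weight of the top class} is
\[
\wgt(M)=\min\{\,t\ge0 \mid [M]\in\Img\big((e_t)_*:H_n(P^t\Omega M)\to H_n(M)\big)\}.
\]
\end{definition}

This is an integral form of Toomer's invariant \cite{To}, and the homological counterpart of the weight used in \cite{IM}. The observations above give $\cupl(M;\Q)\le\wgt(M)\le\cat(M)$.

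Our main theorem answers the first question.

\begin{thm}\label{thm:main}
Every closed connected manifold $M$ satisfies $\catsys(M)\le\cat(M)$. If $M$ is oriented, then moreover $\catsys(M)\le\wgt(M)$.
\end{thm}

For stable systoles, we can list all the inequalities which hold. Let $b_k$ denote the $k$-th Betti number of $M$.

\begin{thm}\label{thm:stable}
Let $M$ be orientable, and let $a\in\R^n_{\ge0}$ satisfy $a_k=0$ whenever $b_k=0$. Then the following are equivalent.
\begin{enumerate}
\item There is a constant $C$ such that $\prod_{a_k>0}\stsys_k(g)^{a_k}\le C\vol(g)$ for every $g$.
\item The vector $a$ lies in the convex hull of $\cN(M)$.
\end{enumerate}
Consequently $\catst(M)=\cupl(M;\Q)$.
\end{thm}

In the absence of torsion and of a fundamental group, we also obtain the exact value of $\catsys$.

\begin{thm}\label{thm:free}
If $M$ is simply connected and $H_*(M)$ is torsion-free, then $\catsys(M)=\cupl(M;\Q)$.
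\end{thm}

We do not determine $\catsys(M)$ for arbitrary $M$. That problem involves systolic freedom modulo $2$ (see Freedman \cite{Fr}), which we do not study.

Theorems \ref{thm:main} and \ref{thm:free} rest on one lemma. Given $f:X\to K$, we call a compact set $S\subset X$ \emph{$k$-essential for $f$} if
\[
f_*:H_k(S;f^*\cA)\to H_k(K,A;\cA)
\]
is non-zero for some local system $\cA$ on $K$. This depends only on the homotopy class of $f$. If $S$ is $k$-essential for a composite $r\circ h$, then $h(S)$ is $k$-essential for $r$.

\begin{lem}\label{lem:main}
Let $f:M\to K$ be a map and $t\ge0$. Assume one of the following.
\begin{enumerate}
\item[(a)] $M$ is covered by $t{+}1$ open sets on each of which $f$ is compressible.
\item[(b)] $M$ is oriented, $n\ge3$, $f$ is surjective on $\pi_1$, and $f_*[M]$ lies in the image of $(e_t)_*:H_n(P^t(K,A))\to H_n(K)$.
\end{enumerate}
Then there are constants $c,C>0$ and metrics $g_L$ on $M$, for $L\ge1$, with the following properties.
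\begin{enumerate}
\item[(i)] $\vol(g_L)\le CL^t$.
\item[(ii)] If $k\ge1$ and $S\subset M$ is $k$-essential for $f$, then $\cH^k(S)\ge cL$ with respect to $g_L$.
\item[(iii)] If $k\ge1$ and $u\in H^k(K;\R)$ vanishes on $A$, then $f^*u$ is represented by a closed form of $g_L$-comass at most $C_u/L$, where $C_u$ is independent of $L$.
\end{enumerate}
\end{lem}

\begin{prop}\label{prop:bound}
In Lemma \ref{lem:main}, suppose that $A$ is a point, and that $f$ induces an isomorphism on $\pi_1$ and a monomorphism on homology with every system of local coefficients. Then $\catsys(M)\le t$.
\end{prop}
\begin{proof}
Let $z$ be a non-bounding $k$-cycle in a covering space $\widehat M$, with coefficients in $R=\Z$ or $\F_2$. Let $S\subset M$ be the projection of the union of its simplices. Then $\vol(z)\ge\cH^k(S)$ by the area formula. We have $H_k(\widehat M;R)=H_k(M;\mathcal B)$, where the stalks of $\mathcal B$ are the free $R$-modules on the fibres of the covering, and $[z]$ comes from $H_k(S;\mathcal B)$. By hypothesis $\mathcal B\cong f^*\cA$ for some $\cA$, and $f_*[z]\neq0$. Since $H_k(K;\cA)\to H_k(K,A;\cA)$ is injective for $k\ge1$, the set $S$ is $k$-essential. Hence $\vol(z)\ge cL$ for the metric $g_L$, by (ii).

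Since $f^*$ is surjective in real cohomology, (iii) and \eqref{eq:comass} give a bound of the same form for $\stsys_k(g_L)$. Thus $\sys_k(g_L)\ge c'L$ for $1\le k\le n$, with $c'>0$ independent of $L$. By (i), an inequality \eqref{eq:sys} now implies that $L^{d-t}$ is bounded as $L\to\infty$, so $d\le t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:bound} to the identity of $M$. Case (a) gives $\catsys(M)\le\cat(M)$, and case (b) gives $\catsys(M)\le\wgt(M)$ for $n\ge3$. If $M$ is oriented and $n\le2$, then $\cupl(M;\Q)=\cat(M)$, and so $\wgt(M)=\cat(M)$.
\end{proof}

\begin{remark}
The pair $(M\times M,\Delta(M))$ is the fibrewise pointed space studied in \cite{IS,IM}. For its identity map, (a) holds with $t=\tc(M)$, the reduced topological complexity. Hence $M\times M$ has metrics of volume at most $CL^{\tc(M)}$ in which every cycle not homologous to a cycle in the diagonal has volume at least $cL$.
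\end{remark}

\section{Proof of Lemma \ref{lem:main}}\label{sect:lemma}

On $\R^N\times\R^T$, with coordinates $(x,y)$, we consider the flat metrics
\[
\gamma_L=|dx|^2+L^2|dy|^2,\qquad L\ge1,
\]
and the projection $\pr(x,y)=y$. First we prove the estimates (ii) and (iii) in this model.

\begin{prop}\label{prop:stretch}
Let $\Gamma\subset\R^N\times\R^T$ be a compact neighbourhood retract and $r:\Gamma\to K$ a map. Assume that $\R^T$ is covered by open sets $B$ such that $r$ is compressible on $\Gamma\cap\pr^{-1}(B)$. Then the following hold for all $k\ge1$ and $L\ge1$, with constants $c>0$ and $C_u$ independent of $L$.
\begin{enumerate}
\item If $S\subset\Gamma$ is $k$-essential for $r$, then $\cH^k(S)\ge cL$ with respect to $\gamma_L$.
\item If $u\in H^k(K;\R)$ vanishes on $A$, then $r^*u$ is represented by a closed form on a neighbourhood of $\Gamma$ whose $\gamma_L$-comass at points of $\Gamma$ is at most $C_u/L$.
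\end{enumerate}
\end{prop}
\begin{proof}
By compactness, there is $\delta>0$ such that $r$ is compressible on $\Gamma\cap\pr^{-1}(B)$ for every ball $B$ of radius $2\delta$. Choose a bounded open neighbourhood $O$ of $\Gamma$ and a retraction $O\to\Gamma$ which moves points by less than $\delta$. We extend $r$ to $O$ by this retraction. Then
\begin{equation}\label{eq:small}
\text{$r$ is compressible on $O\cap\pr^{-1}(B)$ for every open ball $B$ of radius $\delta$.}
\end{equation}

(1) Put $D=N+T$, and write $p_1,\dots,p_D$ for the coordinates of $p\in\R^N\times\R^T$. Choose $0<\varepsilon\le1$ so that every closed coordinate cube of side $\varepsilon$ which meets $\Gamma$ lies in $O$. Here sides are measured in the coordinates, that is, by $\gamma_1$. Put $c=2^{-D}\varepsilon^D$. Let $S\subset\Gamma$ be compact with $\cH^k(S)<cL$ for $\gamma_L$. We show that $S$ is not $k$-essential.

Firstly, we choose a grid. Call $I\subset\{1,\dots,D\}$ \emph{long} if it has exactly $k$ elements and contains an index greater than $N$. Let $\pi_I:\R^D\to\R^I$ be the coordinate projection. The map $(x,y)\mapsto\pi_I(x,Ly)$ is $1$-Lipschitz from $\gamma_L$ to the standard metric. So for long $I$, the Lebesgue measure of $\pi_I(S)$ satisfies
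\[
|\pi_I(S)|\le L^{-1}\cH^k(S)<c.
\]
For $v\in[0,\varepsilon]^D$, put $\Lambda_I(v)=\pi_I(v)+\varepsilon(\Z+\frac12)^I$. The mean over $v$ of the number of points of $\pi_I(S)\cap\Lambda_I(v)$ is $\varepsilon^{-k}|\pi_I(S)|<2^{-D}$. There are at most $2^D$ long sets, so we can fix $v$ such that
\[
\pi_I(S)\cap\Lambda_I(v)=\emptyset\qquad\text{for every long $I$.}
\]
Since $S$ is compact, there is $0<\eta<\varepsilon/2$ such that, for every $p\in S$, the set
\[
J(p)=\{\,i\mid \operatorname{dist}(p_i,\,v_i+\varepsilon(\Z+\tfrac12))<\eta\,\}
\]
contains no long set. Equivalently,
\begin{equation}\label{eq:J}
\#J(p)<k\quad\text{or}\quad J(p)\subset\{1,\dots,N\}\qquad\text{for every }p\in S.
\end{equation}

Secondly, we deform $S$. Let $Q$ be the finite cubical complex formed by the closed $D$-cubes of the grid $v+\varepsilon\Z^D$ which meet $\Gamma$. Then $\Gamma\subset Q\subset O$. Let $Q'$ be the subcomplex of the faces on which $\pr$ is constant. Define a continuous map $\kappa_i:\R\to\R$ as follows. A number at distance at least $\eta$ from $v_i+\varepsilon(\Z+\frac12)$ is sent to the nearest point of $v_i+\varepsilon\Z$, and $\kappa_i$ is affine on each remaining interval. The product $\kappa=\kappa_1\times\cdots\times\kappa_D$ maps each cube of $Q$ to itself, so $\kappa:Q\to Q$ is homotopic to the identity. The point $\kappa(p)$ lies in a face whose directions belong to $J(p)$. Hence \eqref{eq:J} gives
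\[
\kappa(S)\subset Q^{(k-1)}\cup Q'.
\]

Finally, $H_k(Q^{(k-1)}\cup Q',Q';r^*\cA)=0$ for every $\cA$. Thus the image of $H_k(S;r^*\cA)$ in $H_k(Q;r^*\cA)$ is contained in that of $H_k(Q';r^*\cA)$. Now $Q'$ is a finite disjoint union of subcomplexes, each contained in one fibre of $\pr$. By \eqref{eq:small}, $r$ is compressible on $Q'$, and so $H_k(Q';r^*\cA)$ maps to zero in $H_k(K,A;\cA)$. Therefore $S$ is not $k$-essential.

(2) Let $\omega$ be a closed form on $O$ representing $r^*u$. Cover the closure of $\pr(O)$ by finitely many open balls $B_j$ of radius $\delta$. Take smooth functions $\psi_j$ with compact support in $B_j$ whose sum is $1$ on $\pr(O)$. By \eqref{eq:small}, we have $\omega=d\theta_j$ on $O\cap\pr^{-1}(B_j)$ for some form $\theta_j$. Then $r^*u$ is also represented by
\[
\omega-d\Big(\sum_j(\psi_j\circ\pr)\,\theta_j\Big)=-\sum_j\pr^*(d\psi_j)\wedge\theta_j.
\]
The $\gamma_L$-norm of $\pr^*(d\psi_j)$ is $L^{-1}$ times its $\gamma_1$-norm. The $\gamma_L$-norm of $\theta_j$ is at most its $\gamma_1$-norm, which is bounded on the compact set $\Gamma\cap\pr^{-1}(\operatorname{supp}\psi_j)$. This gives the estimate.
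\end{proof}

For volumes we use the following observation. If $\lambda$ is a linear map of rank at most $t$ between Euclidean spaces and $L\ge1$, then
\begin{equation}\label{eq:det}
\det(1+L^2\lambda^*\lambda)^{1/2}\le(1+\|\lambda\|^2)^{t/2}L^t,
\end{equation}
because $\lambda^*\lambda$ has at most $t$ non-zero eigenvalues.

\begin{proof}[Proof of Lemma \ref{lem:main} in case (a)]
Embed $M$ smoothly in $\R^N$. Let $\phi:M\to\Delta^t\subset\R^{t+1}$ be a smooth partition of unity subordinate to the given cover. We identify $M$ with the graph $\Gamma\subset\R^N\times\R^{t+1}$ of $\phi$, and let $g_L$ be the restriction of $\gamma_L$. Since $d\phi$ has rank at most $t$, \eqref{eq:det} gives (i). The sets $\{y_i>0\}$ and $\R^{t+1}\smallsetminus\Delta^t$ form a cover as in Proposition \ref{prop:stretch}, with $r=f$. The inclusion of $(M,g_L)$ is $1$-Lipschitz, so (ii) and (iii) follow.
\end{proof}

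At this point the inequality $\catsys(M)\le\cat(M)$ is proved. In case (b), only a cycle representing $f_*[M]$ is known to lift to $P^t(K,A)$, and we have to transfer its volume to $M$. The next proposition does this by the method of \cite{Wh1,Ba}.

We realise a finite simplicial complex $Z$ with $N$ vertices in $\R^N$, the vertices being the standard basis vectors. A map $Z\to\R^T$ which is affine on each simplex is then the restriction of a linear map. A map into $Z$ is called smooth if it is smooth as a map into $\R^N$.

\begin{prop}\label{prop:hopf}
Let $Z\subset\R^N$ be a finite connected simplicial complex, $\phi:\R^N\to\R^T$ a linear map and $n\ge3$. There is a constant $C$, depending only on these data, with the following property. Let $M$ be oriented of dimension $n$, let $F:M\to Z$ be surjective on $\pi_1$, and let $z=\sum a_\sigma\sigma$ be a simplicial cycle representing $F_*[M]$. Then for each $L\ge1$ there are a smooth map $h:M\to Z$ homotopic to $F$ and a metric $g$ on $M$ such that
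\[
(h,\phi\circ h):(M,g)\to(\R^N\times\R^T,\gamma_L)
\]
is $1$-Lipschitz and $\vol(g)\le1+C\sum_\sigma|a_\sigma|\,L^{\dim\phi(\sigma)}$.
\end{prop}
\begin{proof}
Call $F$ \emph{normal} if there are disjoint smoothly embedded $n$-simplices $D_j\subset M$, each mapped diffeomorphically onto an $n$-simplex $\sigma_j$ of $Z$, and the rest of $M$ is mapped into $Z^{(n-1)}$. We can make $F$ normal by a homotopy. Indeed, deform it into $Z^{(n)}$, make it smooth over an open subset of each $n$-simplex, and expand a small simplex around a regular value to the whole simplex. Counted with the signs given by the orientations, $\sum_j\pm\sigma_j$ is a cycle representing $F_*[M]$, so it differs from $z$ by a boundary.

For an $(n{+}1)$-simplex $\tau$, take a normal map $S^n\to\partial\tau$ of degree $\pm1$. We may insert it, with a connecting path in $Z^{(n-1)}$, on a small ball of $M$ disjoint from the $D_j$. This adds $\pm\partial\tau$ to the cycle and preserves the homotopy class of $F$ in $Z$. Hence we may assume $\sum_j\pm\sigma_j=z$.

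Suppose that $D_1$ and $D_2$ cover the same simplex $\sigma$ with opposite signs. Let $M_0$ be the complement of the interiors of all the $D_j$. Join $\partial D_1$ to $\partial D_2$ by an arc $\alpha$ in $M_0$ whose ends have the same image. Since $n\ge3$, the homomorphism
\[
\pi_1(M_0)=\pi_1(M)\to\pi_1(Z)=\pi_1(Z^{(n-1)})
\]
is surjective, and we can choose $\alpha$ to be embedded with $F\circ\alpha$ null-homotopic in $Z^{(n-1)}$. The union of $D_1$, $D_2$ and a thin tube around $\alpha$ is a disc, on which $F$ represents $[\sigma]-[\sigma]=0$ in $\pi_n(Z^{(n)},Z^{(n-1)})$. So $F$ can be deformed on this disc, relative to its boundary, into $Z^{(n-1)}$. Repeating this, we arrange that exactly $|a_\sigma|$ of the $D_j$ cover each $\sigma$.

Next we make the map smooth. Put $\delta=1/(4N)$, and take a smooth function $\chi:\R\to[0,\infty)$ whose zero set is $(-\infty,\delta]$. Define
\[
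\rho(x)=(\chi(x_1),\dots,\chi(x_N))\Big/\sum_i\chi(x_i).
\]
If $p\in Z$ and $|x-p|<\delta$, then $\rho(x)$ is defined and lies in the smallest simplex containing $p$. Let $D_j'\subset\operatorname{int}D_j$ be the preimage of the part of $\sigma_j$ where all $n{+}1$ barycentric coordinates are at least $\delta/2$. Choose a smooth map $F':M\to\R^N$ with $|F'-F|<\delta/2$ which equals $F$ near each $D'_j$, and put $h=\rho\circ F'$.

Then $h$ maps into $Z$ and is homotopic to $F$ by a linear homotopy. It maps the open set $M\smallsetminus\bigcup_jD_j'$ into $Z^{(n-1)}$, so it has rank less than $n$ there. On $D'_j$, it is an embedding into $\sigma_j$ followed by the fixed smooth map $\rho:\sigma_j\to\sigma_j$. By \eqref{eq:det}, the positive semi-definite form $g'=(h,\phi\circ h)^*\gamma_L$ therefore has volume at most $C\sum_jL^{\dim\phi(\sigma_j)}$, with $C$ depending only on $Z$, $\phi$ and $n$. We take $g=g'+\epsilon g_0$, where $g_0$ is any metric and $\epsilon>0$ is so small that the volume increases by at most $1$.
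\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:main} in case (b)]
Write $P^i=P^i(K,A)$ and fix $q\ge\max\{t,n{+}1\}$. We regard $P^t$ as the preimage of the face $\Delta^t$ under $s:P^q\to\Delta^q$. By Fact \ref{fact:ganea}, $f$ lifts to $\tilde f:M\to P^q$, and $e_q$ induces isomorphisms on $\pi_1$ and $H_n$. Hence $\tilde f$ is surjective on $\pi_1$, and $\tilde f_*[M]$ comes from $H_n(P^t)$.

Approximate the pair $(P^q,P^t)$ by a weakly equivalent simplicial pair and pass to a large finite subcomplex. We obtain a finite connected complex $Z$, maps $F:M\to Z$ and $j:Z\to P^q$ with $j\circ F\simeq\tilde f$, and a simplicial cycle $z$ which represents $F_*[M]$ and whose simplices are mapped by $j$ into $P^t$.

We may assume that $F$ is surjective on $\pi_1$. Indeed, for each of finitely many generators $\lambda$ of $\pi_1(Z)$, choose $\mu\in\pi_1(M)$ with the same image in $\pi_1(P^q)$. Attach a triangulated $2$-cell to $Z$ along $\lambda\cdot F_*(\mu)^{-1}$, and extend $j$ over it.

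After subdividing $Z$ and $z$, let $\phi:Z\to\Delta^q\subset\R^{q+1}$ be a simplicial approximation to $s\circ j$. Then $\phi(p)$ lies in the smallest face of $\Delta^q$ containing $s(j(p))$. This has two consequences. Firstly, $\phi$ maps the simplices of $z$ into $\Delta^t$. Secondly, $\phi_i(p)>0$ implies $s_i(j(p))>0$, so $r=e_q\circ j$ is compressible on $\{\phi_i>0\}$.

Realise $Z$ in $\R^N$ as above. Let $h$ and $g_L$ be given by Proposition \ref{prop:hopf}. The first consequence gives (i). By the second, Proposition \ref{prop:stretch} applies to the graph $\Gamma\cong Z$ of $\phi$ and the map $r$. The map $(h,\phi\circ h):M\to\Gamma$ is smooth and $1$-Lipschitz, so it does not increase Hausdorff measure, and pulling back along it does not increase comass. Its composite with $r$ is homotopic to $f$. This gives (ii) and (iii).
\end{proof}

\section{Proof of Theorem \ref{thm:stable}}\label{sect:stable}

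A weighted geometric mean of the inequalities in Fact \ref{fact:gromov} shows that (2) implies (1).

Assume (1). Rescaling one metric shows that $\sum_kka_k=n$. If $n\le2$, this already gives (2): for the circle and the $2$-sphere there is only one possible $a$, and for the other orientable surfaces $\cN(M)=\{(2,0),(0,1)\}$. So let $n\ge3$, and suppose that (2) fails. Then there is $w\in\Z^n$ such that
\begin{equation}\label{eq:sep}
\langle w,a\rangle>W:=\max\{\langle w,m\rangle\mid m\in\cN(M)\}.
\end{equation}
Adding a multiple of $(1,2,\dots,n)$ to $w$ changes both sides equally, so we may assume that every $w_k$ is positive. We will construct metrics whose volume grows at most like $L^W$ and whose $k$-th stable systole grows at least like $L^{w_k}$.

\begin{fact}[Serre {\cite[Chapter V]{Se}}]\label{fact:serre}
Let $X$ be a finite complex, $k$ odd and $u\in H^k(X)$. Some non-zero multiple of $u$ is induced from the generator of $H^k(S^k)$ by a map $X\to S^k$.
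\end{fact}

For odd $k$ put $Y_k=S^k$. For even $k$ let $Y_k=S^k\cup e^{2k}\cup\cdots\cup e^{nk}$ be the $n$-th stage of the James model of $\Omega S^{k+1}$. Its rational cohomology is generated as an algebra by the class of degree $k$.

For $1\le k\le n$, choose integral classes $u_{k,1},\dots,u_{k,b_k}$ forming a basis of $H^k(M;\R)$, each induced from the generator of $H^k(Y_k)$ by a map $M\to Y_k$. This is possible by Fact \ref{fact:serre}, applied to $M$ for odd $k$ and to its suspension for even $k$. For $k=1$ we take a basis of $H^1(M;\Z)$. Together these maps give
\[
f:M\to Y'\times Y'',\qquad Y'=(S^1)^{b_1},\quad Y''=\prod_{k=2}^nY_k^{\,b_k},
\]
which is surjective on $\pi_1$.

The product $n$-cells $e$ form a basis of $H_n(Y'\times Y'')$. Define $m(e)\in\Z^n_{\ge0}$ by letting $k\,m_k(e)$ be the total dimension of the factors of $e$ in the copies of $Y_k$. The rational class dual to $e$ is a multiple of a monomial in the generators with $m_k(e)$ factors of degree $k$. Hence
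\[
f_*[M]=\sum_e n_e\,e,\qquad\text{where $n_e\ne0$ only if $m(e)\in\cN(M)$.}
\]

Let $L$ be a positive integer. For $k\ge2$, a based self-map of $S^k$ of degree $L^{w_k}$ induces a self-map of $Y_k$ which multiplies the cell of dimension $ik$ by $L^{iw_k}$. Compose $f$ with the product of these maps and the identity of $Y'$. The resulting map $f_L$ is still surjective on $\pi_1$, and
\begin{equation}\label{eq:fL}
(f_L)_*[M]=\sum_e n_e\,L^{\langle w,m(e)\rangle-w_1m_1(e)}\,e.
\end{equation}

Triangulate $Y'$ and realise it in some $\R^T$. Replace $Y''$ by a homotopy equivalent finite simplicial complex. Triangulate $Z=Y'\times Y''$ so that the projection $\phi:Z\to Y'$ is simplicial. Each $e$ is the cross product of a class in $H_{m_1(e)}(Y')$ with a class of $Y''$. So it is represented by a fixed simplicial cycle whose simplices $\sigma$ satisfy $\dim\phi(\sigma)\le m_1(e)$.

Substitute these cycles in \eqref{eq:fL}, and apply Proposition \ref{prop:hopf} to $f_L$ with stretching factor $L^{w_1}$. We obtain a map $h_L\simeq f_L$ and a metric $g_L$ with
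\[
\vol(g_L)\le C'L^W,
\]
where $C'$ is independent of $L$. For the standard metrics on the targets, $h_L:(M,g_L)\to\R^N$ is $1$-Lipschitz, and $\phi\circ h_L:(M,g_L)\to\R^T$ is $L^{-w_1}$-Lipschitz.

For $k\ge2$, represent the generator corresponding to $u_{k,i}$ by a fixed closed form on a neighbourhood of $Z$. Its pull-back by $h_L$ represents $L^{w_k}u_{k,i}$ and has comass bounded independently of $L$. For $k=1$, represent the generator by a fixed closed form on a neighbourhood of $Y'$. Its pull-back by $\phi\circ h_L$ represents $u_{1,i}$ and has comass at most a constant times $L^{-w_1}$. In both cases \eqref{eq:comass} gives $\stsys_k(g_L)\ge cL^{w_k}$, with $c>0$ independent of $L$.

Now (1) implies that $L^{\langle w,a\rangle-W}$ is bounded as $L\to\infty$, contrary to \eqref{eq:sep}. Thus (1) implies (2).

Finally, consider the stable form of \eqref{eq:sys}, and let $a_k$ be the number of $i$ with $k_i=k$. A degree with $b_k=0$ cannot occur, since then $\stsys_k=\infty$. By (2), $d=\sum_ka_k$ is at most the maximum of $\sum_km_k$ on $\cN(M)$, which is $\cupl(M;\Q)$. This value is attained by Fact \ref{fact:gromov}, so $\catst(M)=\cupl(M;\Q)$. \qed

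\begin{remark}
The convex hull is needed even for integer exponents. For $M=(S^2)^6\,\#\,(S^3)^4$, the inequality $\stsys_2^3\cdot\stsys_3^2\le C\vol$ holds, although every product of a class of degree $2$ with a class of degree $3$ is zero.
\end{remark}

\section{Proof of Theorem \ref{thm:free}}\label{sect:free}

The self-maps of \S\ref{sect:stable} give no growth for cycles modulo $2$. Instead we apply Lemma \ref{lem:main} to a target in which the integral weight is determined by rational cup products.

For $k\ge1$, let $\MU_k$ be the $k$-th space of the $\Omega$-spectrum of complex cobordism. It is $(k{-}1)$-connected and of finite type.

\begin{fact}[Wilson \cite{Wi}; see also \cite{RW}]\label{fact:wilson}
The integral homology of $\MU_k$ is torsion-free. Over every prime field, its Pontryagin algebra is polynomial on generators of even degree if $k$ is even, and exterior on generators of odd degree if $k$ is odd.
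\end{fact}

\begin{prop}\label{prop:wilson}
Let $K$ be a finite product of spaces $\MU_k$ with $k\ge2$. If $x\in H_n(K)$ pairs to zero with every product of $t{+}1$ rational classes of positive degree, then $x$ lies in the image of $(e_t)_*:H_n(P^t\Omega K)\to H_n(K)$.
\end{prop}
\begin{proof}
Denote this image by $F_t$. The filtration of $K\simeq B\Omega K$ by projective spaces gives a spectral sequence whose $E^\infty$-term in total degree $n$ consists of the groups $F_s/F_{s-1}$. Since $\Omega\MU_k\simeq\MU_{k-1}$, the ring $H_*(\Omega K)$ is torsion-free, and the $E^1$-term is its reduced bar complex. This complex is free of finite rank in each bidegree. Its homology with coefficients in a prime field $\F$ is $\operatorname{Tor}^{H_*(\Omega K;\F)}(\F,\F)$.

For each factor of $\Omega K$, Fact \ref{fact:wilson} shows that the Poincar\'e series is independent of $\F$, and hence so is the number of algebra generators in each degree. The dimension of the Tor group in each bidegree is therefore independent of $\F$. By the universal coefficient theorem, the integral $E^2$-term is torsion-free.

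Since $K$ is an infinite loop space, $H^*(K;\Q)$ is the free graded commutative algebra $\Lambda V$ on the dual $V$ of $\pi_*(K)\otimes\Q$. Likewise $H_*(\Omega K;\Q)$ is free graded commutative on $\pi_*(\Omega K)\otimes\Q$. It follows that $E^2_{s,*}\otimes\Q$ has, in each total degree, the same dimension as the space $\Lambda^sV$ of words of length $s$. Summing over $s$, we see that the spectral sequence collapses rationally at $E^2$. As $E^2$ is torsion-free, it collapses integrally too.

Consequently $H_n(K)/F_t$ is torsion-free, and the rank of $F_t$ is the dimension of $\Lambda^{\le t}V$ in degree $n$. Since $e_t^*$ kills $\Lambda^{>t}V$, the space $F_t\otimes\Q$ lies in the annihilator of $\Lambda^{>t}V$, and by dimension it is the whole annihilator. Thus a non-zero multiple of $x$ lies in $F_t$, and so does $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Put $t=\cupl(M;\Q)$. Fact \ref{fact:gromov} gives $\catsys(M)\ge t$. The case $M=S^2$ follows from Theorem \ref{thm:main}, so let $n\ge3$.

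The Atiyah-Hirzebruch spectral sequence for $MU^*(M)$ has a torsion-free $E_2$-term and collapses rationally. Hence it collapses, and $MU^k(M)\to H^k(M)$ is surjective. Lifting a homogeneous basis of $\widetilde H^*(M)$, we obtain a map $f:M\to K$ which is surjective in integral cohomology, with $K$ as in Proposition \ref{prop:wilson}.

Both spaces are simply connected, so all local systems on them are constant. For an abelian group $R$, every non-zero element of $H_k(M;R)=H_k(M)\otimes R$ pairs non-trivially with some integral cohomology class. So $f_*$ is injective with all coefficients. Moreover $f_*[M]$ pairs to zero with all products of $t{+}1$ rational classes of positive degree. By Proposition \ref{prop:wilson}, condition (b) of Lemma \ref{lem:main} holds, and Proposition \ref{prop:bound} gives $\catsys(M)\le t$.
\end{proof}

\begin{remark}
The difference $\cat-\catsys$ can be arbitrarily large. Let $E$ be the pull-back of the Hopf bundle $S^7\to S^{15}\to S^8$ along a smooth map $S^3\times S^5\to S^8$ of degree one. By the Gysin sequence, $H^*(E)$ is free with generators in degrees $0,3,5,10,12,15$, and the product of the generators of degrees $3$ and $5$ is zero. Thus $\cupl(E;\Q)=2$, and Theorem \ref{thm:free} gives $\catsys(E^m)=2m$. The minimal model of $E$ is $\Lambda(x_3,y_5,z_7)$ with $dz=xy$. So the top class of $E^m$ is represented by a word of length $3m$, and $\cat(E^m)\ge3m$ by \cite[\S29]{FHT}.
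\end{remark}

\end{document}
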